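\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newc\relax
\newcommand{\fa}{\varphi}
\newcommand{\ii}{\mathrm i}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\fh}{\mathfrak h}

\title{KPZ approximating equation, its dissipative perturbations and the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Funaki and Quastel regularized the KPZ equation by mollifying both the noise and the nonlinearity, so that a smeared Brownian motion is invariant, and found the limit as the mollifier is removed. We keep the mollifier fixed and let the time $T$ tend to infinity. We prove that the stationary solution converges to the KPZ fixed point, for every mollifier and every smoothing length. In particular, its height has the Baik-Rains limit law. The equation is not linearized by the Cole-Hopf transform and has no comparison principle.

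The proof adds a reversible dissipation of strength $\sqrt{\log T}$. This restores the comparison principle with high probability and places the height variance between those of two KPZ equations with different viscosities. A correlation inequality shows that these two variances are close, with a polynomial rate. The dissipation is then removed by analytic continuation.
\end{abstract}

\section{Introduction and main results}

The Kardar-Parisi-Zhang (KPZ) equation
\begin{equation}\label{kpz}
\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\dot W(t,x),\qquad x\in\R,
\end{equation}
describes an interface driven by a space-time white noise $\dot W$. It is interpreted through its Cole-Hopf solution $h=\log Z$, where $Z$ solves the It\^o equation
\begin{equation}\label{she}
\partial_tZ=\tfrac12\partial_x^2Z+Z\dot W.
\end{equation}
The main prediction of the theory is that the small-scale structure of a growth model does not affect its long-time behavior. After a time $T$, height fluctuations of order $T^{1/3}$ over distances $T^{2/3}$ should be governed by one Markov process, the KPZ fixed point \cite{MQR,DOV}. For \eqref{kpz} itself this is a theorem; see Wu \cite{Wu}, and also Quastel and Sarkar \cite{QS} and Vir\'ag \cite{Vir}. We use it in the following form. If $Z(0,\cdot)=e^B$ with $B$ a two-sided Brownian motion, then
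\begin{equation}\label{known}
(T/2)^{-1/3}\big\{\log Z(Tt,2^{1/3}T^{2/3}x)+\tfrac1{24}Tt\big\}\Longrightarrow\fh(t,x),\qquad T\to\infty,
\end{equation}
in the sense of finite-dimensional distributions on $[0,\infty)\times\R$. Here $\fh$ is the KPZ fixed point started from $\sqrt2B$.

Funaki and Quastel \cite{FQ} introduced the KPZ approximating equation
\begin{equation}\label{fq}
\partial_th=\tfrac12\partial_x^2h+\tfrac12\big((\partial_xh)^2-\xi^\e\big)*\eta^\e*\eta^\e+\dot W*\eta^\e.
\end{equation}
Here $\eta\in C_0^\infty(\R)$ is even with $\int\eta=1$, $\eta^\e(x)=\e^{-1}\eta(x/\e)$ and $\xi^\e=\|\eta^\e\|_{L^2}^2$. We put no sign condition on $\eta$. They showed that the law of $B*\eta^\e$ is invariant up to height shifts. They also showed that, on a torus and at a fixed time, the solution converges to $\log Z+t/24$ as $\e\downarrow0$.

By scaling, the limit $\e\downarrow0$ is a limit of weak nonlinearity, as in the weak universality theorems of \cite{HQ,GP}. The original prediction concerns \eqref{fq} with $\e$ {\it fixed}, and this is the problem studied here.

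Convergence to the KPZ fixed point is known for a number of solvable models \cite{MQR,DOV,QS,Wu,ACH}, and certain exclusion processes with longer jumps have been compared with solvable ones \cite{QS,DZ}. All these models have order-preserving couplings. For some further models the fluctuation exponents are known; see \cite{BQS} for \eqref{kpz} and \cite{QV,LNS} for non-solvable systems.

Equation \eqref{fq} has no known exact formulas, and the Cole-Hopf transform does not linearize it. It does not preserve order either: the linearization of its nonlinear term is an integral operator which annihilates constants, so that its kernel takes both signs.

To state the results, let $\bS_M=\R/M\mathbb Z$ and let $B^M$ be the Brownian bridge on $\bS_M$ with $B^M(0)=0$. We write $h^{\e,M}$ for the solution of \eqref{fq} on $\bS_M$ started from $B^M*\eta^\e$, and $Z^M$ for that of \eqref{she} started from $e^{B^M}$. We write $Z^\infty$ for the solution on $\R$ started from $e^B$. Finally, $h^\e=h^{\e,\infty}$ denotes any limit in law of $h^{\e,M}$ along a sequence $M\to\infty$. This is how the stationary solution on $\R$ is constructed in \cite{FQ}.

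\begin{thm}\label{thm1}
Fix $\eta$ and $\e>0$, and set
$$
\fh_T(t,x)=(T/2)^{-1/3}\big\{h^\e(Tt,2^{1/3}T^{2/3}x)-h^\e(0,0)\big\}.
$$
For all $0\le t_1<\dots<t_n$, the vector $(\fh_T(t_i,\cdot))_{i\le n}$ converges in law on $C(\R)^n$, as $T\to\infty$, to $(\fh(t_i,\cdot))_{i\le n}$.
\end{thm}

A change of scale turns the coefficient of the nonlinear term into the parameter $\e$. The theorem therefore covers every strength of the nonlinearity. To our knowledge, it is the first convergence to the KPZ fixed point for a growth model at fixed coupling that has neither exact formulas nor an order-preserving coupling.

\begin{cor}\label{cor}
The law of $\fh_T(1,0)$ converges to the Baik-Rains distribution. As distributions in $(x,y)$,
$$
E[\partial_x\fh_T(1,x)\,\partial_y\fh_T(0,y)]\longrightarrow\tfrac12g''(x-y),
$$
where $g(x)=\operatorname{Var}\fh(1,x)$ is the scaling function of Pr\"ahofer and Spohn \cite{PS}.
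\end{cor}

Theorem \ref{thm1} follows from \eqref{known} and our second result, whose proof uses no exact formulas. It shows that the relation $h^\e\approx\log Z+t/24$ of \cite{FQ} holds in law at long times without removing the mollifier.

\begin{thm}\label{thm2}
Fix $\eta$, $\e>0$ and $R\ge1$. There are $c,C>0$ with the following property. Let $T\ge2$, $T^{1/2}\le M\le\infty$, $t_j\in[0,T]$ and $|x_j|\le T$, and let $k_j\in\R$ satisfy $\sum_jk_j=0$ and $\sum_j|k_j|\le RT^{-1/3}$. Then
$$
\Big|E\,e^{\ii\sum_jk_jh^{\e,M}(t_j,x_j)}-E\,e^{\ii\sum_jk_j\{\log Z^M(t_j,x_j)+t_j/24\}}\Big|\le Ce^{-c\sqrt{\log T}}.
$$
\end{thm}

\begin{rem}
Our results concern stationary initial data and the quadratic nonlinearity. We do not treat flat or narrow wedge data, nor the general nonlinearities of \cite{HQ}.
\end{rem}

The paper is organized as follows. Section 2 gives an interpolation formula for two equations with a common invariant measure. Comparing such dynamics by Duhamel's formula and Dirichlet forms is an idea of \cite{QS}. Gaussian integration by parts against polymer densities is used in \cite{GQ}. Section 3 extends the formula to the Cole-Hopf solution and shows that its variance is Lipschitz in the viscosity. Section 4 adds a dissipation of strength $\tau\asymp\sqrt{\log T}$ to \eqref{fq} and proves that the error in Theorem \ref{thm2} is then a negative power of $T$. The characteristic function is bounded and holomorphic in $\tau$ on a half-plane containing $0$. Continuation to $\tau=0$ raises the error to a power of order $1/\tau$, which gives $e^{-c\sqrt{\log T}}$.

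\section{Interpolation between approximating equations}

Replacing $\eta$ by $\eta^\e$, we take $\e=1$, and we choose $r\ge1$ with $\operatorname{supp}\eta\subset[-r,r]$. Until Section \ref{sec:end} we work on $\bS_M$ with $10r\le M<\infty$. Kernels are periodized, $|x-y|$ is the distance on the torus, and $\lan f,g\ran=\int fg\,dx$ is bilinear. The constants $c,C$ depend only on $\eta$ and $R$.

\subsection{Equations with a common invariant measure}

Let $\mu$ be the law of $B^M$, regarded as a law on heights modulo constants. Write $h'=\partial_xh$ and $D_x=\de/\de h(x)$. For smooth functionals $\Theta$ and $\omega$ which are invariant under $h\mapsto h+{\rm const}$, Gaussian integration by parts reads
\begin{equation}\label{ibp}
E^\mu[\omega\,D_x\Theta]=E^\mu[\Theta\,D_x^*\omega],\qquad D_x^*=-h''(x)-D_x,
\end{equation}
as distributions in $x$. We control the local size of $h$ by
$$
H(x)=\sup\big\{|h(y)-h(z)|\,|y-z|^{-1/4}:\ y\ne z,\ y,z\in[x-2r,x+2r]\big\}.
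$$
By the Gaussian concentration inequality, uniformly in $M$ and $x$,
\begin{equation}\label{tail}
\mu\Big(\sup_{|y-x|\le1}H(y)>K\Big)\le Ce^{-cK^2}.
\end{equation}
For $0<\de\le1$ put $v^\de=\eta^\de*h'$. Since $\int(\eta^\de)'=0$,
\begin{equation}\label{vH}
|v^\de(z)|\le C_1\de^{-3/4}H(x),\qquad |z-x|\le r,
\end{equation}
with some $C_1\ge1$.

Fix a smooth even function $f$ such that $f(v)=v^2/2$ for $|v|\le1$, $0\le f'(v)\le\min(v,2)$ for $v\ge0$, and $f'$ is constant on $[2,\infty)$. Set $f_K(v)=K^2f(v/K)$ and
$$
b^\de=\tfrac12\eta^\de*\{(v^\de)^2-\xi^\de\},\qquad
b^{\de,K}=\eta^\de*\{f_K(v^\de)-\tfrac12\xi^\de\},\qquad
e^{\de,K}=b^{\de,K}-b^\de.
$$
We consider the equations
\begin{equation}\label{gen}
\partial_th=Qh''+b(h)+\sqrt{2Q}\,\dot W,\qquad h(0)=B^M,
\end{equation}
where $b=b^\de$ or $b=b^{\de,K}$. The operator $Q$ is either a constant $\nu\ge\frac12$, or
\begin{equation}\label{Q}
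Q_\tau g=(\tfrac12+\tau)g+\tau\,m*g,\qquad m(x)=e^{-|x|}(1+|x|)^{-2},\quad\tau\ge0.
\end{equation}
Since $\|m\|_{L^1}<1$, the operator $Q_\tau$ is positive. If $Q=\frac12$ and $b=b^1$, then $\eta*h$ is the solution $h^{1,M}$ of \eqref{fq}.

We call \eqref{gen} {\it regular} if $b=b^{\de,K}$. In this case $b$ maps $C(\bS_M)$ into every $C^k(\bS_M)$, with bounded derivatives of all positive orders. The equation is globally well posed. For smooth $\fa$, the derivatives of $\lan h(t),\fa\ran$ with respect to the initial value are smooth kernels with deterministic bounds. The generator is
$$
\mathcal L=-\int D_x^*(QD)(x)\,dx+\lan b,D\ran.
$$
Its first term is a symmetric Ornstein-Uhlenbeck generator. Its second term is antisymmetric, because
$$
\lan h'',b\ran=\int(v^\de)'f_K(v^\de)\,dx=0,\qquad \int D_xb(x)\,dx=0,
$$
the latter by $\int\eta^\de(\eta^\de)'=0$. Both identities survive projection on finitely many Fourier modes, and the computations with $\mathcal L$ are justified by this projection.

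Hence the tilt of $h(t)$ has law $\mu$ for all $t$, and the time-reversed process solves \eqref{gen} with drift $-b$; compare Section 2 of \cite{FQ}. As $b(-h)=b(h)$, the process $t\mapsto-h(s-t)$ solves \eqref{gen} itself, with a noise independent of the tilt of $h(s)$ and of the future.

These facts extend to $b=b^\de$. Indeed, $0\le f_K(v)\le v^2/2$. By stationarity, the drift of $v^\de(t)$ is therefore bounded in $L^2(P;H^1(\bS_M))$ uniformly in $K$, and $\sup_{t\le T}\|v^\de(t)\|_\infty$ is tight in $K$. Thus the solution with $b^\de$ is global. It agrees on $[0,T]$ with the solution with $b^{\de,K}$, with probability tending to one as $K\to\infty$.

\subsection{The dependence of the nonlinearity on the mollifier}

The difference of two nonlinearities is the divergence of a local antisymmetric kernel. We write $(ag)(x)=\int a(x,y)g(y)dy$.

\begin{lem}\label{lem:a}
For $0\le\de_0\le\de_1\le1$ there are kernels $a=a^{\de_0,\de_1}(x,y;h)$ with the following properties. They are linear in $h'$, antisymmetric in $(x,y)$, additive in the interval $[\de_0,\de_1]$, and zero for $|x-y|>2r$. They satisfy
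\begin{equation}\label{abound}
\int|a(x,y)|\,dy\le C\de_1^{1/4}H(x).
\end{equation}
If $\de_0>0$, then
\begin{equation}\label{adiv}
b^{\de_1}(y)-b^{\de_0}(y)=\int D_x^*a(x,y)\,dx.
\end{equation}
\end{lem}

\begin{proof}
The odd function $\zeta^\de(x)=-x\de^{-1}\eta^\de(x)$ satisfies $\partial_\de\eta^\de=(\zeta^\de)'$, and its $L^1$-norm does not depend on $\de$. Put $a^{\de_0,\de_1}=\int_{\de_0}^{\de_1}a_\de\,d\de$, where
$$
a_\de(x,y)=\int\big\{\zeta^\de(x-z)\eta^\de(y-z)-\eta^\de(x-z)\zeta^\de(y-z)\big\}v^\de(z)\,dz.
$$
By \eqref{vH}, $\int|a_\de(x,y)|dy\le C\de^{-3/4}H(x)$, which gives \eqref{abound}.

For \eqref{adiv}, we drop the superscript $\de$. Since $\zeta'$ is even and $\eta'$ is odd,
$$
-\int h''(x)a_\de(x,\cdot)\,dx=\int h'(x)\partial_xa_\de(x,\cdot)\,dx
=\eta*(v\,\partial_\de v)+\zeta*(vv')=\tfrac12\partial_\de(\eta*v^2).
$$
Moreover $D_xv(z)=\eta'(z-x)$ and $\int\eta\eta'=0$, so that
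$$
\int D_xa_\de(x,y)\,dx=-\int\zeta\eta'=\int\zeta'\eta=\tfrac12\partial_\de\xi^\de.
$$
Subtracting, we obtain $\int D_x^*a_\de(x,\cdot)dx=\partial_\de b^\de$.
\end{proof}

\subsection{The interpolation formula}

Fix times $t_j\in[0,T]$, smooth probability densities $\fa_j$, and real numbers $k_j$ with $\sum k_j=0$. Set
$$
X_j=\lan h(t_j),\fa_j\ran,\qquad\Gamma=E\,e^{\ii\sum_jk_jX_j}.
$$
For $s\notin\{t_j\}$ define
$$
\Psi_s(h)=E\big[e^{\ii\sum_{t_i<s}k_iX_i}\,\big|\,h(s)=h\big],\qquad
\Phi_s(h)=E\big[e^{\ii\sum_{t_j>s}k_jX_j}\,\big|\,h(s)=h\big],
$$
using the backward and the forward equation started at $h$, respectively. A height shift multiplies $\Psi_s$ and $\Phi_s$ by opposite phases. Their products are thus functions of the tilt and can be integrated against $\mu$.

\begin{prop}\label{prop:int}
Consider two regular equations, labeled $l=0,1$, with data $Q^l$ and $b^{\de_l,K_l}$, where $\de_0\le\de_1$. Define $\Psi_s$ by equation $0$ and $\Phi_s$ by equation $1$. Put $a=a^{\de_0,\de_1}$ and $e=e^{\de_1,K_1}-e^{\de_0,K_0}$. Then
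\begin{equation}\label{int}
\Gamma_1-\Gamma_0=\int_0^TE^\mu\Big[-\lan D\Psi_s,(Q^1-Q^0-a)D\Phi_s\ran+\Psi_s\lan e,D\Phi_s\ran\Big]ds.
\end{equation}
If $Q^0=\nu$, then
\begin{equation}\label{energy}
2\nu\int_0^TE^\mu\|D\Psi_s\|_{L^2}^2\,ds\le1,
\end{equation}
and the same holds for $\Phi_s$ if $Q^1=\nu$.
\end{prop}

\begin{proof}
The function $s\mapsto E^\mu[\Psi_s\Phi_s]$ is the characteristic function of the process that follows equation $0$ before time $s$ and equation $1$ afterwards. It is continuous, and it passes from $\Gamma_1$ to $\Gamma_0$. By the Kolmogorov equations, its derivative between the times $t_j$ is
$$
E^\mu[\Psi_s(\mathcal L_0-\mathcal L_1)\Phi_s]
=E^\mu\big[\lan D\Psi_s,(Q^1-Q^0)D\Phi_s\ran-\Psi_s\lan b^{\de_1}-b^{\de_0}+e,D\Phi_s\ran\big].
$$
By \eqref{adiv} and \eqref{ibp},
$$
E^\mu[\Psi_s\lan b^{\de_1}-b^{\de_0},D\Phi_s\ran]
=\iint E^\mu[a(x,y)D_x(\Psi_sD_y\Phi_s)]\,dxdy=E^\mu\lan D\Psi_s,aD\Phi_s\ran,
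$$
because $a$ is antisymmetric and $D_xD_y\Phi_s$ is symmetric. This proves \eqref{int}.

Under equation $0$, the process $e^{\ii\sum_{t_j>s}k_jX_j}\Psi_s(h(s))$ is a backward martingale bounded by one. Its quadratic variation has density $2\nu\|D\Psi_s\|_{L^2}^2$, which gives \eqref{energy}. The argument for $\Phi_s$ uses the forward martingale.
\end{proof}

\section{Cole-Hopf solution and its dependence on the viscosity}

\subsection{Passage to the Cole-Hopf solution}

Let $\nu\ge\frac12$, and let $Z_t(z,x)$ be the fundamental solution of $\partial_tZ=\nu Z''+(2\nu)^{-1/2}Z\dot W$ on $\bS_M$. It is continuous and positive for $t>0$. We use the following known result. As $\de\downarrow0$, the solution of \eqref{gen} with $Q=\nu$ and $b=b^\de$ converges to
\begin{equation}\label{CH}
h^\nu(t,z)=2\nu\log\int Z_t(z,x)e^{h(0,x)/2\nu}dx+c_\nu t,
\end{equation}
in the sense of the joint laws of finitely many variables $\lan h(t),\fa\ran$. Here $c_\nu$ is a constant and $c_{1/2}=1/24$. See Theorem 1.1 of \cite{FQ} for one time, and \cite{Ho} and Theorems 1.1--1.3 of \cite{FH} for convergence as a process. These results are stated for $\eta^\de*h$, which has the same limit as $h$ by stationarity. General $\nu$ and $M$ follow by scaling.

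For given $\nu,M,T$, choose $K_n$ so large that $E^\mu\|e^{1/n,K_n}\|_\infty^2\le1/n$, and that the solutions with $b^{1/n,K_n}$ and $b^{1/n}$ agree on $[0,T]$ with probability at least $1-1/n$. We call the regular equations with $Q=\nu$ and $b=b^{1/n,K_n}$ the {\it approximants} of $h^\nu$. They converge to $h^\nu$, and their time-reversal property passes to the limit.

For any of our equations, let $\alpha_j(s,x)$, $s<t_j$, be the derivative of $X_j$ with respect to $h(s,x)$ under the forward equation. Let $\beta_i(s,x)$, $s>t_i$, be the derivative of $X_i$ under the backward equation. A bar denotes the conditional expectation given $h(s)=h$. For $h^\nu$, formula \eqref{CH} gives
\begin{equation}\label{poly}
\begin{aligned}
\bar\alpha_j(s,x)&=\int\fa_j(z)E\bigg[\Big(\int\frac{Z_{t_j-s}(z,y)}{Z_{t_j-s}(z,x)}\,e^{(h(y)-h(x))/2\nu}dy\Big)^{-1}\bigg]dz,\\
\bar\beta_i(s,x)&=\int\fa_i(z)E\bigg[\Big(\int\frac{Z_{s-t_i}(z,y)}{Z_{s-t_i}(z,x)}\,e^{-(h(y)-h(x))/2\nu}dy\Big)^{-1}\bigg]dz,
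\end{aligned}
\end{equation}
where $E$ is over $Z$ only. The functions $\alpha_j$ and $\beta_i$ are probability densities in $x$. Differentiating under the expectation,
\begin{equation}\label{dom}
|D\Phi_s|\le\sum_{t_j>s}|k_j|\bar\alpha_j,\qquad|D\Psi_s|\le\sum_{t_i<s}|k_i|\bar\beta_i.
\end{equation}

If $h=0$, or if $h$ is averaged under $\mu$, translation invariance shows that $\bar\alpha_j$ is a convolution of $\fa_j$ with a probability density. The same holds for $\bar\beta_i$. Hence
\begin{equation}\label{sup}
E^\mu\bar\alpha_j(s,x)\le\|\fa_j\|_\infty,\qquad
\bar\alpha_j\le e^{\operatorname{osc}h/2\nu}\|\fa_j\|_\infty,\qquad
\bar\beta_i\le e^{\operatorname{osc}h/2\nu}\|\fa_i\|_\infty.
\end{equation}

Write $\Gamma(\nu)$, $\Psi^\nu_s$ and $\Phi_s^\nu$ for the objects of Section 2.3 defined by $h^\nu$.

\begin{lem}\label{lem:lim}
{\rm (1)} Formula \eqref{int} remains true when equation $0$ is replaced by $h^\nu$, with $Q^0=\nu$, $a=a^{0,\de_1}$ and $e=e^{\de_1,K_1}$.\\
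{\rm (2)} For $\nu,\nu'\ge\frac12$,
\begin{equation}\label{nunu}
\Gamma(\nu')-\Gamma(\nu)=-(\nu'-\nu)\int_0^TE^\mu\lan D\Psi^\nu_s,D\Phi^{\nu'}_s\ran\,ds.
\end{equation}
{\rm (3)} For $T\ge1$, $t\le T$ and every smooth probability density $\fa$,
$$
\|\lan h^\nu(t)-h^\nu(0),\fa\ran\|_{L^2(P)}\le C\nu T(1+\|\fa\|_{H^1}).
$$
\end{lem}

\begin{proof}
In (1) and (2), $M$ and $T$ are fixed and heights are normalized to have mean zero. Let $\Psi_s^n$ be defined by the $n$th approximant of $h^\nu$. We have $|\Psi_s^n|\le1$, and the law of the tilt of $h(s)$ does not depend on $n$. Convergence in law therefore implies $\Psi^n_s\to\Psi^\nu_s$ weakly in $L^2(\mu)$. By \eqref{energy} and \eqref{ibp}, $D\Psi^n\to D\Psi^\nu$ weakly in $L^2(ds\,d\mu\,dx)$.

In \eqref{int}, the function $D\Phi_s$ is bounded and does not depend on $n$. By \eqref{abound}, $a^{1/n,\de_1}D\Phi\to a^{0,\de_1}D\Phi$ strongly in $L^2(ds\,d\mu\,dx)$. Also $e^{1/n,K_n}\to0$ in $L^2$. Thus we may let $n\to\infty$, and (1) follows.

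For (2), apply (1) with equation $1$ the $n$th approximant of $h^{\nu'}$. As before, $D\Phi^n\to D\Phi^{\nu'}$ weakly, and the term with $e$ tends to zero by \eqref{energy}. By antisymmetry, the term with $a$ equals $-\int E^\mu\lan a^{0,1/n}D\Psi^\nu_s,D\Phi_s^n\ran ds$. It tends to zero, since \eqref{abound}, \eqref{dom} and \eqref{sup} give
$$
\|a^{0,1/n}D\Psi^\nu_s\|_\infty\le Cn^{-1/4}\|H\|_\infty\,e^{\operatorname{osc}h/2\nu}\sum_i|k_i|\,\|\fa_i\|_\infty.
$$

For (3), consider an approximant and put $a=a^{1/n,1}$. By \eqref{adiv} and antisymmetry, its drift tested against $\fa$ is
$$
\nu\lan h'',\fa\ran+\lan b^1+e^{1/n,K_n},\fa\ran-\int D_x^*(a\fa)(x)\,dx.
$$
The first two terms and the martingale part satisfy the required bound by stationarity. Call the last term $U$. Its $H_{-1}$-norm satisfies
$$
\|U\|_{-1}^2:=\sup_\Theta E^\mu\big[2U\Theta-\nu\|D\Theta\|_{L^2}^2\big]\le\nu^{-1}E^\mu\|a\fa\|_{L^2}^2\le C\|\fa\|_{H^1}^2.
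$$
The Kipnis-Varadhan inequality $E(\int_0^tU\,ds)^2\le24t\|U\|_{-1}^2$ (Lemma 2.4 of \cite{KLO}) and Fatou's lemma complete the proof.
\end{proof}

\subsection{A correlation inequality}

For $t_i<t_j$, let $V_{ij}(\nu)=E(X_j-X_i)^2$, computed for $h^\nu$.

\begin{prop}\label{prop:lip}
For $\nu,\nu'\ge\frac12$, we have $|V_{ij}(\nu')-V_{ij}(\nu)|\le2|\nu'-\nu|\,T\|\fa_j\|_\infty$.
\end{prop}

\begin{proof}
Define $\bar\beta_i$ by $h^\nu$ and $\bar\alpha_j$ by $h^{\nu'}$, and fix $s\in(t_i,t_j)$ and $x$. By \eqref{poly}, $\bar\alpha_j(s,x)$ is a decreasing function of the field $h(\cdot)-h(x)$, and $\bar\beta_i(s,x)$ is an increasing one. Under $\mu$ this field is a Brownian bridge, so its covariances are nonnegative.

Pitt's theorem \cite{Pitt} states that increasing functions of a Gaussian vector with nonnegative covariances are nonnegatively correlated. It extends to our functionals by piecewise linear interpolation of $h$, using continuity and \eqref{sup}. Therefore
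$$
E^\mu[\bar\beta_i(s,x)\bar\alpha_j(s,x)]\le E^\mu\bar\beta_i(s,x)\,E^\mu\bar\alpha_j(s,x)\le\|\fa_j\|_\infty E^\mu\bar\beta_i(s,x).
$$
Integrating in $x$, we get $E^\mu\lan\bar\beta_i,\bar\alpha_j\ran\le\|\fa_j\|_\infty$.

Now apply \eqref{nunu} and \eqref{dom} to the two observables $X_i,X_j$ with coefficients $-k,k$. The characteristic functions of $X_j-X_i$ for $\nu$ and $\nu'$ differ by at most $k^2|\nu'-\nu|T\|\fa_j\|_\infty$. Take real parts, divide by $k^2/2$, and let $k\to0$.
\end{proof}

\section{Dissipative perturbation and proofs of Theorems \ref{thm1} and \ref{thm2}}

Let $T,M,t_j,x_j,k_j$ be as in Theorem \ref{thm2}, with $M<\infty$. We may assume that $T$ is large. Take a smooth probability density $\fa^0\le T^{-1/2}$ supported in $[-T^{1/2},T^{1/2}]$, and set
$$
\fa_j=\|m\|_{L^1}^{-1}\,(m*\fa^0)(\cdot-x_j).
$$
Since $M\ge T^{1/2}$ and $|m'|\le3m$, after periodization
\begin{equation}\label{phi}
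\|\fa_j\|_\infty\le CT^{-1/2},\qquad\|\fa_j\|_{H^1}\le C.
\end{equation}
Let $\Gamma^\tau$ be the characteristic function of Section 2.3 for \eqref{gen} with $Q=Q_\tau$ and $b=b^1$. Our goal is to compare $\Gamma^0$ with $\Gamma(\frac12)$.

Put $K=A\sqrt{\log T}$ and
$$
w(x)=H(x)^2\,1_{\{H(x)>K/C_1\}},\qquad w_j^*=\sup_x\frac{w(x)}{1+|x-x_j|}.
$$
By \eqref{tail} and $\sum_n(1+|n|)^{-2}<\infty$, we have $E^\mu(w^*_j)^2\le Ce^{-cK^2}$ uniformly in $M$. We fix $A$ so large that the first of the following bounds holds; the other two follow from \eqref{vH} and the definitions:
\begin{equation}\label{w}
\|w_j^*\|_{L^2(\mu)}\le CT^{-10},\qquad|e^{1,K}|\le Cw,\qquad H\le K+w.
\end{equation}

\begin{prop}\label{prop:main}
There is $C_0\ge1$ such that, with $\tau_*=C_0K$,
$$
|\Gamma^\tau-\Gamma(\tfrac12)|\le CT^{-1/6}\sqrt{\log T}\qquad\text{for all }\tau\in[\tau_*,2\tau_*].
$$
\end{prop}

\subsection{Positivity and a Harnack inequality}

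Our choice of $m$ has three properties. In the sense of distributions,
\begin{equation}\label{m1}
m''=n-6\de_0,\qquad m\le n\le11m,\qquad\textstyle\int n=6,
\end{equation}
where $\de_0$ is here the Dirac mass. This holds because $m''/m=(1+\frac2{1+x})^2+\frac2{(1+x)^2}$ for $x>0$ and $m'(0+)=-3$. Moreover,
\begin{equation}\label{m2}
m*m\le Cm,\qquad m(x+y)\le Cm(x)\quad\text{for }|y|\le2r.
\end{equation}
The first bound follows from $e^{-|x-y|-|y|}\le e^{-|x|}$ and the corresponding bound for $(1+|x|)^{-2}$. All these properties survive periodization.

\begin{lem}\label{lem:har}
There are $C_0,C_2$ with the following property. Let $C_0K\le\tau\le T$, and let $g(s,z)$ be continuous with $|g|\le2K$. Then there are probability densities $\rho_s$, $0\le s\le t_j$, such that every solution of
\begin{equation}\label{lin}
\partial_sq=Q_\tau q''+\eta*(g\,(\eta'*q))+\sigma
\end{equation}
satisfies
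\begin{equation}\label{rep}
\lan q(t_j),\fa_j\ran=\lan q(s),\rho_s\ran+\int_s^{t_j}\lan\sigma(s'),\rho_{s'}\ran\,ds'.
\end{equation}
For every $h$, with $a=a^{0,1}$,
\begin{gather}
m*\rho_s\le C_2\rho_s,\qquad\int|a(x,y)|\rho_s(y)\,dy\le C_2H(x)\rho_s(x),\label{har}\\
\lan w,\rho_s\ran+\|w\rho_s\|_\infty\le CT^2w_j^*.\label{loc}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{m1}, the operator in \eqref{lin} is
$$
(\tfrac12+\tau)q''(x)+\int J_s(x,y)\{q(y)-q(x)\}\,dy,
$$
where
$$
J_s(x,y)=\tau n(x-y)+\int\eta(x-z)g(s,z)\eta'(z-y)\,dz.
$$
The last integral is bounded by $CK$, vanishes for $|x-y|>2r$, and has zero integral in $y$. For $C_0$ large, therefore,
$$
\tfrac12\tau\,m(x-y)\le J_s(x,y)\le12\tau\,m(x-y),\qquad\int J_s(x,y)\,dy=6\tau.
$$
So the operator generates a diffusion with jumps. Run it backward from time $t_j$ with initial law $\fa_j$, and let $\rho_s$ be its density at time $s$. Then \eqref{rep} holds.

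Let $p_t$ be the heat kernel of $(\frac12+\tau)\partial_x^2$. The density satisfies
$$
\rho_s=e^{-6\tau(t_j-s)}p_{t_j-s}*\fa_j+\int_s^{t_j}e^{-6\tau(s'-s)}p_{s'-s}*\Big(\int J_{s'}(x,\cdot)\rho_{s'}(x)dx\Big)ds'.
$$
Recall that $\fa_j$ is a convolution with $m$. The bounds on $J$ then show that
$$
\tfrac12\,m*\pi_s\le\rho_s\le12\,m*\pi_s
$$
for some nonnegative function $\pi_s$. By \eqref{m2}, $m*\rho_s\le C\rho_s$, and $\rho_s(y)\le C\rho_s(x)$ for $|x-y|\le2r$. Together with \eqref{abound}, this gives \eqref{har}.

The jump rates are at most $12\tau m$. Hence
$$
\int|x-x_j|\rho_s(x)\,dx\le C(T^{1/2}+\tau T)\le CT^2.
$$
Since $\rho_s(x)\le C\int_{|y-x|\le1}\rho_s(y)dy$, we also get $(1+|x-x_j|)\rho_s(x)\le CT^2$. These two bounds give \eqref{loc}.
\end{proof}

We enlarge $C_0$, if necessary, so that $C_0\ge2C_2$ and $C_0\ge1$.

\subsection{Proof of Proposition \ref{prop:main}}

Let $\tau\in[\tau_*,2\tau_*]$. Let $\tilde h$ solve the regular equation with $Q=Q_\tau$ and $b=b^{1,K}$. Write $\tilde\Gamma$ for its characteristic function and $\tilde V_{ij}$ for its value of $E(X_j-X_i)^2$.

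\vskip2mm\noindent{\it Step 1.} We first remove the truncation. Let $h$ solve the equation with $Q_\tau$ and $b^1$, with the same noise and initial value as $\tilde h$. Then $q=\tilde h-h$ solves \eqref{lin} with $q(0)=0$ and $\sigma=e^{1,K}(h)$. The coefficient $g$ is the average of $f_K'$ between $\eta*h'$ and $\eta*\tilde h'$. By \eqref{rep}, \eqref{loc}, \eqref{w} and the stationarity of $h$,
$$
E|\lan q(t_j),\fa_j\ran|\le CT^3\,E^\mu w_j^*\le CT^{-7}.
$$
Consequently
\begin{equation}\label{step1}
|\tilde\Gamma-\Gamma^\tau|\le CT^{-7}.
\end{equation}

\vskip2mm\noindent{\it Step 2.} From now on, $\alpha_j$ is the forward derivative for $\tilde h$, and $\beta_i^\nu$ is the backward derivative for $h^\nu$, where $\frac12\le\nu\le C\tau$. The linearization of the equation for $\tilde h$ is \eqref{lin} with $g=f_K'(\eta*\tilde h')$ and $\sigma=0$. Thus $\alpha_j(s,\cdot)$ is a density $\rho_s$ as in Lemma \ref{lem:har}, and \eqref{dom} holds for $\Phi_s$. Since $H$ and $w$ depend only on $h(s)$, the bounds \eqref{har} and \eqref{loc} also hold for $\bar\alpha_j$.

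Set $\mathcal B_\nu=Q_\tau-\nu-a^{0,1}$ and $\bar\nu=\frac12+(C_2+\frac32)\tau$. By \eqref{w}, $C_2H\le\frac12\tau+C_2w$. Therefore \eqref{har} gives the pointwise bounds
\begin{equation}\label{sand}
\mathcal B_{1/2}\,\bar\alpha_j\ge\tfrac12\tau\bar\alpha_j-C_2w\bar\alpha_j,\qquad
\mathcal B_{\bar\nu}\,\bar\alpha_j\le C_2w\bar\alpha_j.
\end{equation}
With \eqref{dom}, it also gives
\begin{equation}\label{abs}
|\mathcal B_{1/2}D\Phi_s|\le\sum_{t_j>s}|k_j|(C\tau+C_2w)\bar\alpha_j.
\end{equation}
Since $\bar\beta^\nu_i$ is a probability density, \eqref{loc} and \eqref{w} imply
\begin{equation}\label{bad}
\int_{t_i}^{t_j}E^\mu\lan\bar\beta_i^\nu,w\bar\alpha_j\ran\,ds\le CT^{-7},\qquad
\|\lan|e^{1,K}|,\alpha_j\ran\|_{L^2(P)}\le CT^{-8}.
\end{equation}

\vskip2mm\noindent{\it Step 3.} For $t_i<t_j$, we show that
\begin{equation}\label{I}
I_{ij}:=\int_{t_i}^{t_j}E^\mu\lan\bar\beta_i^{1/2},\bar\alpha_j\ran\,ds\le CT^{1/2}.
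\end{equation}
Apply Lemma \ref{lem:lim}-(1) on the interval $[t_i,t_j]$ to the two observables $X_i,X_j$ with coefficients $-k,k$. The integrand in \eqref{int} becomes
$$
-k^2E\big[e^{\ii kY_s}\lan\beta_i^\nu,\mathcal B_\nu\alpha_j\ran\big]+\ii k\,E\big[e^{\ii kY_s}\lan e^{1,K},\alpha_j\ran\big].
$$
Here $Y_s$ is $X_j-X_i$ for the process that follows $h^\nu$ before time $s$ and $\tilde h$ afterwards.

We have $\|Y_s\|_{L^2(P)}\le CT^2$. Indeed, the increment before time $s$ is bounded by Lemma \ref{lem:lim}-(3) and \eqref{phi}. The increment after time $s$ is bounded directly from the equation for $\tilde h$, by stationarity. The remaining term $\lan h(s),\fa_j-\fa_i\ran$ has variance at most $CT$.

Take real parts, divide by $-k^2/2$, and let $k\to0$. Past and future are independent given $h(s)$, so dominated convergence yields
$$
\tilde V_{ij}-V_{ij}(\nu)=2\int_{t_i}^{t_j}\Big(E^\mu\lan\bar\beta_i^\nu,\mathcal B_\nu\bar\alpha_j\ran+E\big[Y_s\lan e^{1,K},\alpha_j\ran\big]\Big)ds.
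$$
By \eqref{bad}, the second term contributes at most $CT^{-5}$ in absolute value. We use this identity for $\nu=\frac12$ and for $\nu=\bar\nu$. Since $\bar\beta_i^\nu\ge0$, \eqref{sand} and \eqref{bad} give
$$
\tau I_{ij}\le\tilde V_{ij}-V_{ij}(\tfrac12)+CT^{-5},\qquad
\tilde V_{ij}\le V_{ij}(\bar\nu)+CT^{-5}.
$$
Adding these and using Proposition \ref{prop:lip} and \eqref{phi}, we find
$$
\tau I_{ij}\le2\bar\nu T\|\fa_j\|_\infty+CT^{-5}\le C\tau T^{1/2}.
$$
This is \eqref{I}.

\vskip2mm\noindent{\it Step 4.} Finally, apply Lemma \ref{lem:lim}-(1) to all the observables, with $\nu=\frac12$. By \eqref{dom}, \eqref{abs}, \eqref{bad} and \eqref{I},
$$
|\tilde\Gamma-\Gamma(\tfrac12)|\le C\tau\sum_{t_i<t_j}|k_i||k_j|I_{ij}+CT^{-7}\le C\tau\,T^{-2/3}T^{1/2}.
$$
Together with \eqref{step1}, this proves the proposition.\qed

\subsection{Analytic continuation in the strength of the dissipation}

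\begin{lem}\label{lem:an}
The function $\tau\mapsto\Gamma^\tau$, $\tau\ge0$, extends to a holomorphic function on $\{\operatorname{Re}\tau>-\frac14\}$ with $|\Gamma^\tau|\le1$.
\end{lem}

\begin{proof}
For $\kappa\in\R$, let $\mathcal H_\kappa$ be the space of functionals satisfying $\Theta(h+c)=e^{\ii\kappa c}\Theta(h)$ for all constants $c$, with squared norm $E^\mu|\Theta|^2$. Multiplication by $e^{\ii k\lan h,\fa_j\ran}$ is an isometry from $\mathcal H_\kappa$ to $\mathcal H_{\kappa+k}$. For any $K'<\infty$, the flow of $\partial_th=b^{1,K'}(h)$ preserves $\mu$, so it acts isometrically on $\mathcal H_\kappa$.

Consider next the semigroup of \eqref{gen} with $b=0$ and $Q=Q_\tau$. It is diagonal in an orthonormal basis of $\mathcal H_\kappa$ which does not depend on $\tau$. The basis consists of $\exp(\ii\kappa M^{-1}\int h)$ times products of Hermite polynomials of degrees $n_l$ in the real Fourier coefficients of $h'$. If $p_l$ are the wave numbers, the eigenvalues are
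$$
\exp\Big\{-t\Big(\kappa^2M^{-1}\hat Q_\tau(0)+\sum_ln_lp_l^2\hat Q_\tau(p_l)\Big)\Big\},\qquad
\hat Q_\tau(p)=\tfrac12+\tau(1+\hat m(p)).
$$
Since $0<1+\hat m<2$, these formulas define contractions which depend holomorphically on $\tau$ for $\operatorname{Re}\tau>-\frac14$.

Now approximate \eqref{gen} with $b=b^{1,K'}$ by alternating the nonlinear flow and the linear equation on a partition of $[0,T]$ containing the $t_j$. The resulting characteristic function is a matrix element, between constant functions, of a finite product of the above operators. It is therefore holomorphic on the half-plane and bounded by one.

For real $\tau\ge0$, this splitting scheme converges as the mesh tends to zero, because the drift is Lipschitz. The limit converges to $\Gamma^\tau$ as $K'\to\infty$, by Section 2.1. Two applications of Vitali's theorem complete the proof.
\end{proof}

\begin{lem}\label{lem:two}
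Let $G$ be holomorphic on $\{\operatorname{Re}z>-\frac14\}$ with $|G|\le1$. Suppose that $|G|\le\theta<1$ on $[\tau_*,2\tau_*]$, where $\tau_*\ge1$. Then $|G(0)|\le\theta^{c/\tau_*}$ for a universal $c>0$.
\end{lem}

\begin{proof}
The function $G_1(z)=G(\tau_*z-\frac14)$ is bounded by one on the right half-plane and by $\theta$ on $[\frac54,2]$. Let $\omega(z)$ be the harmonic measure of this segment in the right half-plane slit along it. The two-constants theorem (\cite{Ran}, Section 4.3) gives $|G_1(z)|\le\theta^{\omega(z)}$.

The function $\omega$ is positive and harmonic, and it vanishes on the imaginary axis. By Hopf's lemma, $\omega(x)\ge cx$ for $0<x\le\frac14$. Take $x=1/(4\tau_*)$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $M<\infty$. Apply Lemma \ref{lem:two} to $G(\tau)=\frac12\{\Gamma^\tau-\Gamma(\frac12)\}$. By Proposition \ref{prop:main} and Lemma \ref{lem:an}, we may take $\theta=T^{-1/7}$ for large $T$. Since $\tau_*=C_0A\sqrt{\log T}$, we obtain
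\begin{equation}\label{final}
|\Gamma^0-\Gamma(\tfrac12)|\le2e^{-c\sqrt{\log T}}.
\end{equation}

It remains to replace the averages $X_j$ by point values. The process defining $\Gamma^0$ satisfies $\eta*h=h^{1,M}$. The one defining $\Gamma(\frac12)$ is $\log Z^M+t/24$. At each time, both have tilt $\mu$. Hence, in $L^2(P)$, $X_j$ is within $CT^{1/4}$ of both $h(t_j,x_j)$ and $\eta*h(t_j,x_j)$. The replacement changes each characteristic function by at most $CT^{1/4}\sum|k_j|\le CT^{-1/12}$.

The constants do not depend on $M$. As $M\to\infty$, $Z^M$ converges in law to $Z^\infty$; see Section 3.6 of \cite{FQ}. The case $M=\infty$ follows by passing to the limit along the sequence which defines $h^\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix finitely many points $(t_j,x_j)$ and real numbers $\lambda_j$. Apply Theorem \ref{thm2}, with time horizon $T\max(1,\max_jt_j)$, to the points $(Tt_j,2^{1/3}T^{2/3}x_j)$ with coefficients $(T/2)^{-1/3}\lambda_j$, and to the point $(0,0)$ with the coefficient that makes the sum zero. By \eqref{known},
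$$
E\,e^{\ii\sum\lambda_j\fh_T(t_j,x_j)}\longrightarrow E\,e^{\ii\sum\lambda_j\fh(t_j,x_j)}.
$$
So the finite-dimensional distributions converge. For each $t$, the process $\fh_T(t,\cdot)-\fh_T(t,0)$ is a mollified Brownian motion with diffusion coefficient $2$, recentered at the origin. This gives tightness on $C(\R)^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The variable $\fh(1,0)$ has the Baik-Rains law \cite{BR,BCFV}, which gives the first assertion.

For $\psi\in C_0^\infty(\R)$, the variables $\lan\partial_x\fh_T(t,\cdot),\psi\ran$ are centered Gaussians with bounded variances. Products of two such variables are therefore uniformly integrable, and Theorem \ref{thm1} gives convergence of their expectations. The limit is identified by applying $\partial_x\partial_y$ to the identity $\operatorname{Var}(\fh(1,x)-\fh(0,y))=g(x-y)$.
\end{proof}

\end{document}
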